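\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\MTh}{\mathsf{MTh}}
\newcommand{\FTh}{\mathsf{FTh}}
\newcommand{\Win}{\mathsf{Win}}
\newcommand{\sz}{\mathrm{sz}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title[Linear dynamical systems with decidable monadic theories]
{Linear Dynamical Systems with Decidable Monadic Theories: a Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A trace of a linear dynamical system is an $\omega$-word that records when the orbit $s,Ms,M^2s,\dots$ visits given semialgebraic sets. We classify the rational systems all of whose traces have decidable monadic second order theories, and prove that every other system is computationally universal. More precisely:
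\begin{enumerate}[label=(\alph*)]
\item If the orbit involves a repeated non-zero eigenvalue and an eigenvalue whose argument is an irrational multiple of $\pi$, then it has a trace from which every recursive $\omega$-word can be extracted by a finite automaton. Otherwise, all traces have decidable monadic theories.
\item The signs of one non-degenerate integer linear recurrence sequence, with roots of multiplicity at most two, form such a universal word.
\item Model checking linear dynamical systems has Turing degree exactly $\mathbf 0''$. This holds already for linear temporal logic, one polynomial inequality and one system of dimension four.
\end{enumerate}
Neither the multiplicity two nor the dimension four can be lowered.
\end{abstract}
\maketitle

\section{Introduction}

Which $\omega$-words $(\N,\le,P)$ have a decidable monadic second order theory (``MSO-theory'')? The question goes back to B\"uchi \cite{Buchi} and to Elgot and Rabin \cite{ER}. General answers were given by Semenov \cite{Semenov} and by Rabinovich and Thomas \cite{RT}. Kuske, Liu and Moskvina \cite{KLM} showed that, in the sense of recursion theory, these answers cannot be simplified: for a word given by a program, having a decidable MSO-theory is a $\Sigma_3$-complete property.

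The hard words in \cite{KLM} are manufactured from Turing machines. One would like to know where the border runs for words that come from simple mathematical processes. Much of the recent work concerns the \emph{traces} of linear dynamical systems, which include the sign words of linear recurrence sequences. Deciding their theories is known as the model checking problem for such systems.

\begin{enumerate}
\item Almagor, Karimov, Kelmendi, Ouaknine and Worrell \cite{AKKOW} proved that the sign word of a recurrence without repeated roots has a decidable MSO-theory. Their proof rests on almost periodicity, which they show can fail when a root is repeated; see also \cite{toric}.
\item Model checking is decidable in dimension at most three \cite{KOW,loops}. From dimension four on, an algorithm would settle open problems in Diophantine approximation \cite{survey}. Such hardness results leave open whether an algorithm exists; see \cite{Markov} for the case of Markov chains.
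\item Undecidability has been obtained in richer settings. Hilbert's tenth problem can be encoded if the starting point ranges over a semialgebraic set \cite{multiple}. Karimov, Nieuwveld and Ouaknine \cite{KNO} prove undecidability for first order structures that contain addition, or the values of a recurrence as a function. Neither result concerns the trace of a single orbit.
\end{enumerate}

This paper locates the border for every rational system, and determines what lies beyond it. Call a system \emph{wild} if its orbit involves both a repeated non-zero eigenvalue and an irrational rotation, and \emph{tame} otherwise. Call a recursive word \emph{universal} if every recursive $\omega$-word can be obtained from it by a first order definable transducer. The results are as follows.

\begin{enumerate}[label=(\alph*)]
\item Section~\ref{sec:dichotomy} presents the dichotomy. All traces of a tame system have decidable MSO-theories, and every wild system has a universal trace (Theorem~\ref{thm:main}). The first half is an easy consequence of \cite{AKKOW}. The second half is our main result.
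\item Sections~\ref{sec:arith} to~\ref{sec:universal} prove the second half. The proof works for every irrational angle and needs no lower bounds from transcendence theory.
\item Section~\ref{sec:consequences} draws consequences. There is a non-degenerate integer recurrence such that a word is recursive if and only if a finite automaton can print it while reading the signs of that recurrence. Model checking has degree $\mathbf 0''$ from dimension four on. We also treat Markov chains and bi-infinite traces.
\end{enumerate}

Here is the idea. A wild system gives access to $n$ and to $\tan n\theta$, so a trace can record when a planar lattice comes close to the curve $t=\tan^Nx$. Occasionally a lattice line crosses the curve at a very small angle. Its points then act as the marks on a ruler, and a formula can use them to check that certain Laurent polynomials in $z=\tan x$ have almost integral values. Finitely many such checks force the digits of $z$ to solve a Diophantine equation. This alone yields only existential statements. To print a word, a formula must also be able to trust the \emph{absence} of a solution, although the lattice may be badly shaped at most scales. We therefore let the trace certify its own good scales.

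Two classical ideas are used along the way. The evaluation of a polynomial in one digit of a power is taken from Matiyasevich and Robinson \cite{MR}. The collinearity of nearby lattice points close to a convex curve is a standard tool in lattice point counting, see \cite{Huxley}.

\section{Preliminaries}

\subsection{Words and logic}

An \emph{$\omega$-word} is a structure $\alpha=(\N,\le,P_1,\dots,P_r)$ with $P_i\subseteq\N$. It is \emph{recursive} if all $P_i$ are. For $r=1$ we identify it with a sequence in $\{0,1\}^\omega$. Its first order theory and its MSO-theory are denoted $\FTh(\alpha)$ and $\MTh(\alpha)$, and $\alpha[0,n]$ is its restriction to $\{0,\dots,n\}$.

A set $X\subseteq\N$ is \emph{past-definable} in $\alpha$ if $X=\{n\mid\alpha[0,n]\models\delta\}$ for some first order sentence $\delta$. Finite changes preserve this property. So do first order definitions that refer to other past-definable sets and only to positions up to $n$.

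\begin{defi}
The word $\alpha$ \emph{produces} $\beta\in\{0,1\}^\omega$ if there are past-definable sets $X=\{n_0<n_1<\cdots\}$ and $X'$ such that $\beta(k)=1\iff n_k\in X'$ for all $k$. A recursive word is \emph{universal} if it produces every recursive $\beta\in\{0,1\}^\omega$.
\end{defi}

First order sentences define regular languages. Hence, if $\alpha$ produces $\beta$, some deterministic finite automaton prints $\beta$ while reading $\alpha$, at most one letter per step. (Such transductions are studied in \cite{EHK}.) Moreover, $\beta$ is first order interpretable in $\alpha$.

\subsection{Linear systems and recurrences}

A \emph{system} of dimension $d$ is a pair $(M,s)$ with $M\in\Q^{d\times d}$ and $s\in\Q^d$. A subset of $\R^d$ is \emph{semialgebraic} if it is a Boolean combination of polynomial inequalities over $\Q$. By Tarski's quantifier elimination, real algebraic coefficients give the same sets. The \emph{trace} for semialgebraic sets $S_1,\dots,S_r$ is the recursive word with $P_i=\{n\mid M^ns\in S_i\}$.

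Let $\chi$ be the monic polynomial of least degree with $\chi(M)s=0$. The \emph{eigenvalues of the system} are the non-zero roots of $\chi$, with their multiplicities in $\chi$.

\begin{defi}
A system is \emph{wild} if it has a repeated eigenvalue and an eigenvalue (possibly the same one) whose argument is an irrational multiple of $\pi$. Otherwise it is \emph{tame}.
\end{defi}

A linear recurrence sequence $(u_n)$ is \emph{simple} if its characteristic roots are simple. It is \emph{non-degenerate} if no quotient of two distinct roots is a root of unity. Its \emph{sign word} has the letter $1$ at $n$ iff $u_n>0$.

\subsection{Recursion theoretic notions}

We write $W_e$ for the $e$th recursively enumerable set and use the recursion theorem \cite{Rogers}. We also use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}: every recursively enumerable subset of $\Z^2$ is a projection of the set of integer zeros of an integer polynomial.

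\begin{lem}\label{lem:degree}
Let $\alpha$ be universal. Then $\MTh(\gamma)\le_m\FTh(\alpha)$ for every recursive word $\gamma$, and both $\FTh(\alpha)$ and $\MTh(\alpha)$ have Turing degree $\mathbf 0''$.
\end{lem}

\begin{proof}
An MSO-sentence can be translated into a deterministic Muller automaton \cite{PP}. Its truth in $\gamma$ is therefore, effectively, a Boolean combination of statements ``$W_e$ is infinite''. Thus $\MTh(\gamma)\le_T\mathbf 0''$, uniformly in a program for $\gamma$.

Enumerate the pairs $(e,a)$ with $a\in W_e$ without repetition, and write down $10^{e+1}$ for each of them. In the resulting recursive word $\beta$, the factor $10^{e+1}1$ occurs infinitely often iff $W_e$ is infinite. Hence $\FTh(\beta)$ is $\Pi_2$-hard and $\MTh(\gamma)\le_m\FTh(\beta)$. As $\alpha$ produces $\beta$, we have $\FTh(\beta)\le_m\FTh(\alpha)$.
\end{proof}

\subsection{Estimates}

The distance from $t\in\R$ to the nearest integer is $\|t\|$. We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$. Implied constants and the meaning of ``large'' may depend on the fixed data: the angle, the polynomials, the predicates and a prime $p$. They never depend on the quantities $z$, $n$, $B$, $b$ that tend to infinity.

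\section{When do all traces of a system have decidable MSO-theories?}\label{sec:dichotomy}

\begin{thm}\label{thm:main}
Let $(M,s)$ be a system.
\begin{enumerate}
\item If it is tame, then each of its traces has a decidable MSO-theory.
\item If it is wild, then its trace for some single semialgebraic set is universal.
\end{enumerate}
\end{thm}

An algebraic number $\mu\ne0$ has its argument in $\Q\pi$ iff $\mu/\bar\mu$ is a root of unity. So one can decide which case applies.

\subsection{Tame systems}

We use the following result.

\begin{thm}[{\cite[Theorem 1.1]{AKKOW}}]\label{thm:simple}
For every simple linear recurrence sequence $(u_n)$ over $\Q$, the word $(\operatorname{sgn}u_n)_n\in\{-,0,+\}^\omega$ has a decidable MSO-theory.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
A trace is determined, letter by letter, by the signs of finitely many sequences $F_j(M^ns)$, $1\le j\le r$, where the $F_j$ are rational polynomials. Deleting a finite prefix does not affect decidability. We may therefore assume that these sequences are linear recurrences whose roots are products of eigenvalues of the system.

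Suppose no eigenvalue is repeated. Then the sequences satisfy a common recurrence whose characteristic polynomial $h(X)$ is squarefree with $h(0)\neq0$. Their interleaving satisfies the recurrence given by $h(X^r)$, which is squarefree too. The trace is MSO-interpretable in the signs of the interleaving, so Theorem~\ref{thm:simple} applies.

Otherwise, there is $L\ge1$ such that the $L$th power of every eigenvalue is a positive real. On each residue class modulo $L$, each sequence has the form $\sum_i q_i(n)\rho_i^n$ with real polynomials $q_i$ and distinct $\rho_i>0$. Its sign is eventually constant there. Hence the trace is ultimately periodic.
\end{proof}

\subsection{Wild systems}

Let $\theta/\pi$ be irrational and put
\[ z_n=\tan n\theta\qquad(n\in\N). \]
A set $P\subseteq\N$ \emph{approximates} a polynomial $H$ if there is a constant $C$ such that, for all large $n$,
\[ n\le H(z_n)-C\ \Longrightarrow\ n\in P\ \Longrightarrow\ n\le H(z_n)+C. \]
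The following theorem will be proved in Sections~\ref{sec:arith} to~\ref{sec:universal}.

\begin{thm}\label{thm:core}
There are $H_0,\dots,H_{r-1}\in\Q[z]$ with the following property. If $\theta/\pi$ is irrational and $P_i$ is a recursive set approximating $H_i$ for each $i<r$, then $(\N,\le,P_0,\dots,P_{r-1})$ is universal.
\end{thm}

We first merge the $r$ predicates into one. Let $H_r=z^\Delta$, where $\Delta$ is even and exceeds the degrees of the other $H_i$. Define $\alpha_\theta\in\{0,1\}^\omega$ by
\begin{equation}\label{eq:alpha}
\alpha_\theta(n)=1\iff\sum_{i=0}^{r}H_i(z_{n+i})>n.
\end{equation}

\begin{lem}\label{lem:single}
If $\theta/\pi$ is irrational and $\alpha_\theta$ is recursive, then $\alpha_\theta$ is universal.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_\theta$, and call $m$ a \emph{peak} if $|z_m|>C_0$. For two peaks $m,m'$, the number $(m-m')\theta$ is within $2/C_0$ of $\pi\Z$. We can thus fix $C_0$ such that distinct peaks are more than $2r$ apart.

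A large position carrying $1$ has the form $m-i$ for a peak $m$ and some $0\le i\le r$. At such a position, the sum in \eqref{eq:alpha} is $H_i(z_m)+O(1)$. If $\alpha(m-i)=1$ and $m$ is large, then $|z_m|$ is large, so $\alpha(m-r)=1$ by the choice of $\Delta$. Consequently, among the large positions, those that carry $1$ and are preceded by $r$ zeros are exactly the positions $m-r$ where $m$ is a peak and $\alpha(m-r)=1$.

For $i<r$, let $P_i$ be the set of all $m\ge2r$ with
\[ \alpha(m-2r)=\dots=\alpha(m-r-1)=0,\qquad\alpha(m-r)=\alpha(m-i)=1. \]
A large $m$ belongs to $P_i$ iff it is a peak and $\alpha(m-i)=1$. So $P_i$ approximates $H_i$. It is recursive and past-definable in $\alpha$. Hence $\alpha$ produces every word that $(\N,\le,P_0,\dots,P_{r-1})$ produces, and Theorem~\ref{thm:core} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\lambda$ be a repeated eigenvalue, and let $\mu$ be an eigenvalue with argument $\theta\notin\Q\pi$. The vectors $M^js$ with $j<\deg\chi$ are linearly independent. Therefore every algebraic solution of the recurrence given by $\chi$ has the form $L(M^ns)$ for a linear form $L$ with algebraic coefficients. Choose $L_1,L_2,L_3$ for the solutions $\lambda^n$, $n\lambda^n$ and $\mu^n$. At the point $M^ns$ we have
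\[ n=\frac{L_2}{L_1}\qquad\text{and}\qquad z_{n+i}=\frac{\operatorname{Im}(\mu^iL_3)}{\operatorname{Re}(\mu^iL_3)}. \]
So \eqref{eq:alpha} is a semialgebraic condition on $M^ns$. Hence $\alpha_\theta$ is a trace, and in particular recursive. By Lemma~\ref{lem:single} it is universal.
\end{proof}

\section{How can one real number encode a computation?}\label{sec:arith}

\begin{defi}
A \emph{test} is a pair $(\psi,T)$, where $T\ge1$ is an integer and $\psi\in\Q[z,z^{-1}]$ tends to $+\infty$ with $z$. Let $p$ be a prime. A real number $z>0$ passes the test \emph{loosely} if $\|p\psi(z)\|\le z^{1-T}$, and \emph{tightly} if $\|p\psi(z)\|\le z^{-1-T}$. It passes a set of tests if it passes each member.
\end{defi}

The tests will be fixed once and for all, and $p$ will play the role of a program. We proceed from many unknowns to two integers, and from there to one real number.

\subsection{A Diophantine equation}

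If $p$ is the $e$th prime, put $W(p)=W_e$. Fix an integer polynomial $Q(a,m,\bar t)$ such that, for $a,m\in\Z$, there is an integer tuple $\bar t$ with $Q(a,m,\bar t)=0$ iff $a$ is a prime and $m\in W(a)$. For $m\in W(p)$ let
\[ \sz_p(m)=\min\{p^2+m^2+|\bar t|^2\mid \bar t\text{ integral},\ Q(p,m,\bar t)=0\}, \]
where $|\bar t|$ is the Euclidean norm. Note that $\sz_p(m)\ge m$. A pair $(B,m)$ is \emph{valid} (for $p$) if $B$ is a positive multiple of $p$, $m\in W(p)$, and $\sz_p(m)\le B$.

\begin{lem}\label{lem:dioph}
There are $k\ge2$ and $Q_0,\dots,Q_4\in\Z[B,x_1,\dots,x_k]$ such that the following holds for all primes $p$ and integers $B\ge1$. The polynomial $Q_i(B,\cdot)$ has a zero in $(p^{-1}\Z)^k$ with $x_k=m$ iff $(B,m)$ is valid and $m\equiv i\pmod5$. Every such zero satisfies $|x_j|\le B^2$ for all $j$.
\end{lem}

\begin{proof}
Start with the equations
\[ Q(a,m,\bar t)=0,\quad a^2+m^2+|\bar t|^2+\sum_{j=1}^4r_j^2=B,\quad m=5s+i,\quad B=as'. \]
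For each unknown $x$ in them, add a new unknown $x'$ and the equation $x'=x^2$. Finally add an unknown $w$ and the equation $aw=1$. Let $Q_i$ be the sum of the squared differences of the two sides, with $m$ as the last unknown.

If $x$ and $x^2$ lie in $p^{-1}\Z$, then $x\in\Z$. So, in a zero from $(p^{-1}\Z)^k$, all unknowns except $w$ are integers. Then $a$ is a prime with $1/a\in p^{-1}\Z$, that is, $a=p$. The claims now follow from the equations and Lagrange's four-square theorem.
\end{proof}

\subsection{Two integers}

Let $D\ge2$ bound the total degrees of the $Q_i$. Put
\[ d_0=-6,\qquad d_j=9D(D+1)^{j-1}\ \ (1\le j\le k),\qquad K=d_k,\qquad S=6D+1. \]
We store $\bar x$ in the number $y=\sum_{j=1}^kx_jB^{d_j}$. For multi-indices $\nu\in\N^k$ with $|\nu|\le D$, the numbers $\nu\cdot d=\sum_{j=1}^k\nu_jd_j$ are distinct multiples of $9D$. We have $(1+y)^D=\sum_\nu c_\nu\bar x^\nu B^{\nu\cdot d}$, where each multinomial coefficient $c_\nu$ divides $D!$. Write $Q_i=\sum_\nu Q_{i\nu}(B)\bar x^\nu$ and define
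\[ g_i(y,B)=B^{-S}(1+y)^D\sum_\nu\frac{D!}{c_\nu}\,Q_{i\nu}(B)\,B^{-\nu\cdot d}. \]
Substituting $y=\sum_jx_jB^{d_j}$ gives a finite sum
\begin{equation}\label{eq:expand}
g_i(y,B)=\sum_{h\in\Z}\gamma_h(B,\bar x)\,B^{9Dh-S}\qquad\text{with }\gamma_0=D!\,Q_i.
\end{equation}
Each $\gamma_h$ is an integer polynomial of degree at most $D$ in $\bar x$ and at most $D$ in $B$. If all $x_j$ lie in $p^{-1}\Z$ and are $O(B^5)$, then $\gamma_h\in p^{-D}\Z$ and $\gamma_h=O(B^{6D})$. The terms with $h<0$ then add up to $O(B^{-S-4})$.

Let $\cG_i$ consist of the pair $(g_i,S+2)$ and the pairs $(yB^{-d_j},\,d_j-d_{j-1}-4)$ for $1\le j\le k$.

\begin{lem}\label{lem:two}
Let $p$ be a prime and $B$ a large integer.
\begin{enumerate}
\item Let $y=O(B^{K+5})$ be an integer with $\|pg(y,B)\|=O(B^{1-T})$ for all $(g,T)\in\cG_i$. Then $y=mB^K+O(B^{K-1})$ for some $m\equiv i\pmod 5$ such that $(B,m)$ is valid.
\item Let $(B,m)$ be valid and $m\equiv i\pmod5$. Then there is an integer $y=mB^K+O(B^{K-1})$ with $\|pg(y,B)\|=O(B^{-2-T})$ for all $(g,T)\in\cG_i$.
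\end{enumerate}
\end{lem}

\begin{proof}
(1) For $1\le j\le k$, let $y_j$ be a multiple of $B^{d_j}/p$ nearest to $y$, and put $y_{k+1}=0$. The hypotheses give $y-y_j=O(B^{d_{j-1}+5})$ for $1\le j\le k+1$. In particular, $y-y_1$ lies in $p^{-1}\Z$ and is $O(B^{-1})$, so $y_1=y$. The numbers $x_j=(y_j-y_{j+1})B^{-d_j}$ therefore lie in $p^{-1}\Z$, are $O(B^5)$, and satisfy $y=\sum_jx_jB^{d_j}$.

By \eqref{eq:expand},
\[ pg_i(y,B)=\rho+p\gamma_0B^{-S}+O(B^{-S-4}) \]
with $\rho\in p^{-D}\Z$, and the middle term is $O(B^{-1})$. The left side is within $O(B^{-S-1})$ of an integer. Hence $\rho$ is that integer, and $\gamma_0=O(B^{-1})$. As $\gamma_0\in p^{-D}\Z$, we get $Q_i(B,\bar x)=0$. Lemma~\ref{lem:dioph} gives the claim with $m=x_k$.

(2) Take a zero $\bar x$ from Lemma~\ref{lem:dioph} and put $y=\sum_jx_jB^{d_j}$. This is an integer because $p\mid B$. Since $px_j\in\Z$ and $|x_j|\le B^2$, we have $\|pyB^{-d_j}\|=O(B^{d_{j-1}+2-d_j})$, as required. In \eqref{eq:expand}, the term with $h=0$ vanishes. The terms with $h>0$ are integers because $p^D\mid B^{9D-S}$. So $\|pg_i(y,B)\|=O(B^{-S-4})$.
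\end{proof}

\subsection{One real number}

\begin{prop}\label{prop:tests}
There are integers $A>K+2$ and $c\ge1$, and finite sets of tests $\cT_0,\dots,\cT_4$, such that the following hold for every prime $p$.
\begin{enumerate}
\item If $z$ is large and passes $\cT_i$ loosely, then there is a valid pair $(B,m)$ with $c\mid B$, $m\equiv i\pmod5$, and
\begin{equation}\label{eq:code}
z^A=B^A+mB^K+O(B^{K-1}).
\end{equation}
\item If $(B,m)$ is valid, $B$ is a large multiple of $c$, and $m\equiv i\pmod5$, then some $z$ satisfying \eqref{eq:code} passes $\cT_i$ tightly.
\end{enumerate}
Moreover, each $\cT_i$ contains a test whose first component is $z^A$.
\end{prop}

\begin{proof}
Each $g$ occurring in some $\cG_i$ has the form $\sum g_{r,t}\,y^rB^{-t}$ with integers $g_{r,t}$, $0\le r\le D$ and $t\ge1$. Choose $E\ge K+6$ such that $E\ge t$ and $E\ge T+2$ for all $t$ and $T$ that occur. Put $A=(D+3)E$ and
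\[ \psi_g(z)=\sum_{r,t}g_{r,t}\binom{r-t/A}{r}^{-1}z^{rA-t}. \]
The binomial coefficients are positive. The exponents $rA-t$ are distinct and $g$ involves $y$, so $\psi_g$ has positive degree. Let $c$ be a common denominator of the rational numbers $\binom{r-t/A}{j}/\binom{r-t/A}{r}$ with $0\le j<r$.

Suppose $c\mid B$, $y\in\Z$, $|y|\le B^E$, and $|z^A-B^A-y|\le z^{-(D+1)A}$. We claim that
\begin{equation}\label{eq:simulate}
\psi_g(z)\equiv g(y,B)+O(B^{-2E})\pmod 1.
\end{equation}
Replacing $z$ by $(B^A+y)^{1/A}$ changes $\psi_g(z)$ by $O(z^{-A})$. After this replacement,
\[ z^{rA-t}=\sum_{j\ge0}\binom{r-t/A}{j}B^{(r-j)A-t}y^j. \]
The terms with $j<r$ contain a positive power of $B$, so they contribute integers to $\psi_g(z)$. The terms with $j=r$ contribute $g(y,B)$. The remaining ones add up to $O(B^{-A+(D+1)E})=O(B^{-2E})$. This proves \eqref{eq:simulate}.

Let $\cT_i$ consist of the tests $(\pm\psi_g,T)$ for $(g,T)\in\cG_i$, with the sign that makes the leading coefficient positive, and of the four tests
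\[ (z/c,\ A-K-5),\quad(z^2/c^2,\ 2),\quad(z^A,\ (D+1)A+2),\quad(z^{2A},\ 2). \]

(1) The first of these four gives $pz/c=a+O(z^{K+6-A})$ with $a\in\Z$. Then $pz^2/c^2=a^2/p+o(1)$. The second test forces $p\mid a^2$, so $p\mid a$. Thus $z=B+O(z^{K+6-A})$ for a multiple $B$ of $c$. In the same way, the third and fourth tests show that $z^A$ is within $z^{-(D+1)A}$ of an integer. Write this integer as $B^A+y$; then $y=O(B^{K+5})$. By \eqref{eq:simulate}, the remaining tests give the hypotheses of Lemma~\ref{lem:two}(1), and \eqref{eq:code} follows.

(2) Take $y$ from Lemma~\ref{lem:two}(2) and put $z=(B^A+y)^{1/A}$. Since $m\le B$, we have $y=O(B^{K+1})$ and $z=B+O(B^{K+2-A})$. So $z$ passes the four extra tests tightly. By \eqref{eq:simulate} it also passes the others tightly.
\end{proof}

\section{How can a word carry out the tests?}\label{sec:geometry}

\subsection{The lattice and the curve}

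Fix an integer $R\ge2$ such that $z^R\psi\in\Q[z]$ and $\deg\psi+T<R$ for all tests $(\psi,T)$ in $\cT_0\cup\dots\cup\cT_4$. In particular $A<R$. Put
\[ N=80R-1,\qquad G(x)=\tan^Nx\quad(0<x<\pi/2). \]
The \emph{height} of a point $(x,t)$ is $Y(x,t)=t-G(x)$. Let $\theta/\pi$ be irrational and consider the lattice
\[ \Lambda=\{(n\theta-m\pi,\,n)\mid m,n\in\Z\}. \]
It has covolume $\pi$, so the determinant of any two of its vectors lies in $\pi\Z$. If $z_n>0$, put $x_n=\arctan z_n$ and $Y_n=n-z_n^N$. The points $(x_n,n)$ are exactly the lattice points with $0<x<\pi/2$ and $n\ge0$, and $Y_n$ is the height of $(x_n,n)$.

Let $z=\tan x$ be large. For $|x'-x|\le z^{-2}$ we have
\[ \tan x'=z+O(z^2|x'-x|),\qquad G'(x')\asymp z^{80R},\qquad G''(x')\asymp z^{80R+1}. \]
The \emph{drift} of a vector $f=(v,q)$ at $x$ is $u_x(f)=q-G'(x)v$. Taylor's formula gives, for $|v|\le z^{-2}$,
\begin{equation}\label{eq:taylor}
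Y\bigl((x,t)+f\bigr)=Y(x,t)+u_x(f)+O(z^{80R+1}v^2).
\end{equation}
For a second vector $f'=(v',q')$ we have
\begin{equation}\label{eq:det}
\det(f,f')=v\,u_x(f')-v'\,u_x(f).
\end{equation}

Let $H\in\Q[z]$ have degree less than $N$, and let $1\le a<N$. Given sets $P^\pm$ that approximate $z^N+H\pm z^a$, we call $\Win(H,a)=P^+\setminus P^-$ a \emph{window}. As $N$ is odd, the two polynomials are bounded from above for $z\le0$. It follows that, for large $n$,
\begin{align*}
z_n>0\text{ and }|Y_n-H(z_n)|\le\tfrac12z_n^a\ &\Longrightarrow\ n\in\Win(H,a),\\
n\in\Win(H,a)\ &\Longrightarrow\ z_n>0\text{ and }|Y_n-H(z_n)|\le2z_n^a.
\end{align*}
In particular, $n=(1+o(1))z_n^N$ for $n$ in a window. If $n$ and $n'\asymp n$ both lie in windows, the mean value theorem therefore gives
\begin{equation}\label{eq:horizontal}
x_{n'}-x_n=O\bigl(z_n^{-80R}(|n'-n|+|Y_n|+|Y_{n'}|)\bigr).
\end{equation}

We use the following windows:
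\begin{itemize}
\item $\Win(0,jR)$ for $j\in\{28,31,32,39,40,41\}$, whose elements are called \emph{$j$-close};
\item the \emph{unit window} $\Win(z^{30R},28R)$;
\item the window $\Win(z^{30R}\psi,30R-T)$ for each test $(\psi,T)$.
\end{itemize}
The polynomials $H_0,\dots,H_{r-1}$ of Theorem~\ref{thm:core} are those needed to define these windows. They do not depend on $\theta$. From now on we fix sets that approximate them.

\begin{lem}\label{lem:return}
Let $j\in\{32,39\}$ and let $n$ be large and $31$-close. Then there is a $j$-close position $n'>n$ with $n'-n=O(z_n^{(80-j)R})$.
\end{lem}

\begin{proof}
Write $z=z_n$ and $x=x_n$. The vectors $f=(v,q)$ with $|v|\le4\pi z^{-jR}$ and $|u_x(f)|\le\frac14z^{jR}$ form a closed symmetric parallelogram of area $4\pi$. By Minkowski's theorem it contains a non-zero $f\in\Lambda$. Since $|v|<\pi$, we have $q\neq0$, and we may assume $q>0$. Moreover $q=O(z^{(80-j)R})$. By \eqref{eq:taylor}, the height of $(x,n)+f$ has absolute value at most $(\frac14+o(1))z^{jR}$. So $n+q$ is $j$-close.
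\end{proof}

\subsection{Runs}

\begin{defi}
Let $p$ be a prime and $\cT$ a subset of $\cT_0\cup\dots\cup\cT_4$. A \emph{$\cT$-run} is a sequence $n_0<\dots<n_\ell$ of consecutive $32$-close positions, with $\ell\ge p$, such that
\begin{itemize}
\item every $n_j$ is $31$-close and $n_0$ is $28$-close,
\item $n_p$ lies in the unit window, and
\item the window of each test in $\cT$ contains some $n_j$.
\end{itemize}
\end{defi}

For fixed $p$ and $\cT$, a first order formula can say that a run starts at $n_0$ and ends at $n_\ell$, and it only needs to inspect the interval $[n_0,n_\ell]$.

\begin{lem}\label{lem:sound}
If $n_0<\dots<n_\ell$ is a $\cT$-run and $n_0$ is large, then $z_{n_\ell}$ passes $\cT$ loosely.
\end{lem}

\begin{proof}
Let $f_j=(x_{n_{j+1}}-x_{n_j},\,n_{j+1}-n_j)\in\Lambda$. We first show that all $f_j$ are equal. By Lemma~\ref{lem:return} and \eqref{eq:horizontal}, the first coordinate of $f_j$ is $O(z_{n_j}^{-32R})$. By \eqref{eq:taylor}, its drift at either of its end points is $O(z_{n_j}^{31R})$. So \eqref{eq:det} gives $\det(f_{j-1},f_j)=o(1)$, and this determinant must be $0$. If $f_j$ were not primitive, there would be a lattice point strictly between its end points. By \eqref{eq:taylor} its height would be $O(z_{n_j}^{31R})$, which gives a $32$-close position between $n_j$ and $n_{j+1}$. So the $f_j$ are parallel and primitive, with positive second coordinates. They are thus equal to one vector $f$.

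Put $z=z_{n_0}$, $u=u_{x_{n_0}}(f)$ and $L=\lceil3pz^R\rceil$. For $j\le\min(\ell,L)$, we have $z_{n_j}=z+O(z^{-30R})$, and \eqref{eq:taylor} gives
\[ Y_{n_j}=Y_{n_0}+ju+O(z^{18R+1})=ju+O(z^{28R}). \]
As $n_p$ lies in the unit window, $u=z^{30R}/p+O(z^{28R})$. Hence
\[ Y_{n_j}=jz^{30R}/p+O(z^{29R})\qquad(j\le\min(\ell,L)). \]
For $j=L$ this would contradict $31$-closeness, so $\ell<L$.

If $n_j$ lies in the window of $(\psi,T)$, then $Y_{n_j}=z^{30R}\psi(z)+O(z^{30R-T})$. Comparing the two expressions yields $p\psi(z)=j+O(z^{-T})$. The same estimate holds with $z_{n_\ell}$ in place of $z$.
\end{proof}

For the converse, the lattice has to be well distributed. Call $z$ \emph{good} if every closed axis-parallel box of width $z^{-38R}$ and height $z^{42R}$ meets $\Lambda$.

\begin{lem}\label{lem:complete}
Let $z$ be large and good, and let $z$ pass $\cT$ tightly. Then there is a $\cT$-run all of whose positions $n$ satisfy $z_n=z+O(z^{-4R})$.
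\end{lem}

\begin{proof}
Put $x=\arctan z$, $\sigma=G'(x)$ and $u=z^{30R}/p$. We look for a lattice point of very small height and a lattice vector whose drift at this point is almost $u$.

\emph{Step 1: the vector.} There is a lattice point in a box as above around $(z^{-33R},\sigma z^{-33R})$. Let $f=(v,q)$ be the primitive lattice vector pointing to it. Then
\[ 0<v\le2z^{-33R},\qquad q/v=\sigma+O(z^{75R}). \]
Since $z$ is good, $\Lambda$ contains two linearly independent vectors with coordinates $O(z^{-38R})$ and $O(z^{42R})$. One of them is not parallel to $f$. Its determinant with $f$ has absolute value at least $\pi$ and is $O(vz^{42R})$. Hence $1/v=O(z^{42R})$.

\emph{Step 2: the point.} As $f$ is primitive, the lattice vectors $f'=(v',q')$ with $qv'-q'v=\pi$ form a coset of $\Z f$. Choose one with $\pi/u\le v'<\pi/u+v$, and let $\sigma'=q'/v'$. Then
\begin{equation}\label{eq:drift}
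q-\sigma'v=\pi/v'=u+O(u^2v)=u+O(z^{27R}).
\end{equation}
Thus $\sigma'=q/v+O(u/v)=\sigma+O(z^{75R})$. So there is $\xi=x+O(z^{-5R-1})$ with $G'(\xi)=\sigma'$.

The vector $f'$ is primitive. The lattice therefore lies on lines of slope $\sigma'$ at vertical distance $\pi/v'=O(z^{30R})$ from each other. On each line, the lattice points have horizontal distance $v'=O(z^{-30R})$. Take the line whose point above $\xi$ has height in $[0,\pi/v')$. It is parallel to the tangent at $\xi$, and $G''\asymp z^{80R+1}$. So it meets the graph of $G$ at some $\xi'=\xi+O(z^{-25R})$. Let $(\xi_0,n_0)$ be a lattice point on this line with $|\xi_0-\xi'|\le v'$.

Between $\xi_0$ and $\xi'$ we have $G'=\sigma'+O(z^{55R+1})$. Together with \eqref{eq:drift}, this gives
\[ Y(\xi_0,n_0)=O(z^{25R+1}),\qquad u_{\xi_0}(f)=u+O(z^{27R}),\qquad\tan\xi_0=z+O(z^{-4R}). \]

\emph{Step 3: the run.} For $(\psi,T)\in\cT$, let $j_\psi\ge0$ be the integer nearest to $p\psi(z)$. Let $\ell$ be the maximum of $p$ and these integers, so that $\ell=O(z^{R-1})$. For $0\le j\le\ell$, put $n_j=n_0+jq$. Then $x_{n_j}=\xi_0+jv$ and $z_{n_j}=z+O(z^{-4R})$, and \eqref{eq:taylor} gives
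\[ Y_{n_j}=jz^{30R}/p+O\bigl((j+1)z^{27R}\bigr). \]
Hence all $n_j$ are $31$-close and $32$-close, $n_0$ is $28$-close, and $n_p$ lies in the unit window. For $j=j_\psi$, tight passing gives
\[ Y_{n_j}=z^{30R}\psi(z)+O(z^{30R-T-1})=z_{n_j}^{30R}\psi(z_{n_j})+O(z^{30R-T-1}). \]
So $n_j$ lies in the window of $(\psi,T)$.

It remains to see that the $n_j$ are consecutive. Let $n\in[n_0,n_\ell]$ be $32$-close, and put $f''=(x_n-\xi_0,n-n_0)$. Since $\ell q=O(z^{48R})$, the first coordinate of $f''$ is $O(z^{-32R})$ by \eqref{eq:horizontal}. Its drift at $\xi_0$ is $O(z^{32R})$ by \eqref{eq:taylor}. Now \eqref{eq:det} gives $\det(f,f'')=O(z^{-R})$. So $f''$ is an integer multiple of $f$, and $n$ is one of the $n_j$.
\end{proof}

\subsection{Certificates}

We have no control over the continued fraction of $\theta/\pi$, so good numbers may be rare. The word can nevertheless recognise some of them.

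\begin{defi}
A position $n'$ is a \emph{certificate} if it is $41$-close but not $40$-close, and the last $39$-close position before $n'$ exists and is $31$-close.
\end{defi}

The set of certificates is past-definable and does not depend on $p$.

\begin{lem}\label{lem:cert}
\hfill
\begin{enumerate}
\item There are infinitely many certificates.
\item If $n'$ is a large certificate, then every number in $[z_{n'}/2,\,2z_{n'}]$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
(1) There are coprime integers $a,b$ with $b$ arbitrarily large and $|b\theta-a\pi|<\pi/b$. The vector $(b\theta-a\pi,b)$ is primitive. Extend it to a basis of $\Lambda$ by a vector whose second coordinate lies in $[0,b)$. Since the determinant is $\pm\pi$, the first coordinate of that vector has absolute value at most $2\pi/b$. This basis yields three facts, with constants independent of $b$.
\begin{enumerate}[label=(\roman*)]
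\item Every point of the plane is within $O(1/b)$ horizontally and $O(b)$ vertically of a lattice point.
\item For fixed $C$, only $O(1)$ lattice vectors $(v,q)$ satisfy $|v|\le C/b$ and $|q|\le Cb$.
\item Every non-zero lattice vector $(v,q)$ satisfies $|v|b+2\pi|q|/b\ge\pi$.
\end{enumerate}
Put $Z=b^{1/(40R)}$. By (i), every number in $[Z,2Z]$ is good.

Let $n$ be any $31$-close position with $Z/2\le z_n\le3Z$. By (i), there is a lattice point $(x_{n'},n')$ near $(x_n,n+C_1b)$. Its height is $C_1b+O(b)$, and $n'-n=C_1b+O(b)$, where the implied constants do not depend on $C_1$. Fix $C_1$ so large that $n<n'\le n+2C_1b$ and $n'$ is not $40$-close. For large $b$, the position $n'$ is $41$-close. So $n'$ is a certificate unless some $39$-close position lies strictly between $n$ and $n'$. By \eqref{eq:horizontal} and \eqref{eq:taylor}, such a position gives a lattice vector $f=(v,q)$ with
\begin{equation}\label{eq:short}
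0<q\le2C_1b,\qquad|v|\le C_2/b
\end{equation}
and $u_{x_n}(f)=O(Z^{39R})$. Here $C_2$ is a further constant.

We choose $n$ so that there is no such vector. As $\tan x$ runs through $[Z,2Z]$, the slope $\sigma=G'(x)\asymp b^2$ runs through an interval of length $\asymp b^2$. By (ii), only $O(1)$ vectors satisfy \eqref{eq:short}. If one of them satisfies $|q-\sigma v|<Z^{39R+1}$ for some such $\sigma$, then $1/|v|=O(b)$ by (iii). So this inequality holds only on a set of slopes of total length $O(Z^{79R+1})=o(b^2)$. Choose $z=\tan x\in[Z,2Z]$ with $G'(x)$ outside this set.

Lemma~\ref{lem:complete}, for $\cT=\emptyset$ and $p=2$, provides a $31$-close position $n$ with $z_n=z+O(z^{-4R})$. Then $G'(x_n)=G'(x)+O(Z^{76R})$. Hence $|u_{x_n}(f)|\ge\frac12Z^{39R+1}$ for all $f$ satisfying \eqref{eq:short}. So $n'$ is a certificate.

(2) Let $n$ be the last $39$-close position before $n'$, and put $z=z_n$. The proof of (1) shows that there are infinitely many $39$-close positions, so $n$ is large. By Lemma~\ref{lem:return}, there is a $39$-close position $n''>n$ with $n''-n=O(z^{41R})$. Since $n'$ is not $40$-close, we have $n<n'<n''$.

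By \eqref{eq:horizontal}, the vectors from $(x_n,n)$ to $(x_{n'},n')$ and to $(x_{n''},n'')$ have coordinates $O(z^{-39R})$ and $O(z^{41R})$. If they were parallel, \eqref{eq:taylor} would give $Y_{n'}=O(z^{39R})$, and $n'$ would be $40$-close. So they are linearly independent. Hence every point of the plane is within $O(z^{-39R})$ horizontally and $O(z^{41R})$ vertically of $\Lambda$. As $z_{n'}\asymp z$, the claim follows.
\end{proof}

\section{Which words does an irrational rotation produce?}\label{sec:universal}

We can now show that it produces all recursive words. A solution of the Diophantine equation, once visible, reappears at all later good scales. We therefore read off only the \emph{largest} solution that is currently visible, and arrange that this solution changes very rarely.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let the approximating sets be recursive, and let $\beta\in\{0,1\}^\omega$ be recursive. The set of certificates is then recursive, and it is infinite by Lemma~\ref{lem:cert}.

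\medskip\noindent\textbf{Construction.}
Given a prime $p$, we enumerate numbers $m_{-1}=0,m_0,m_1,\dots$ as follows. Once $m_{j-1}$ has been enumerated, search for a zero of $Q(p,m_{j-1},\cdot)$. If one is found, compute $\sz_p(m_{j-1})$. Then find a certificate $\nu_j$ and a number $m_j$ such that
\begin{gather}
2\,\sz_p(m_{j-1})<\nu_j^{1/N}<m_j/2,\label{eq:gaps}\\
m_j\equiv1+\beta(j)+2\,(j\bmod2)\pmod5,\label{eq:label}
\end{gather}
and enumerate $m_j$. By the recursion theorem, there is a prime $p$ for which the enumerated set is $W(p)$. Fix this $p$. By induction, all searches succeed. So $W(p)=\{0<m_0<m_1<\cdots\}$, and $\sz_p$ is increasing on this set.

For large $B$, let $\lambda(B)$ be the largest $j$ with $\sz_p(m_j)\le B$. Put $h=\operatorname{lcm}(p,c)$. If $B$ is a large multiple of $h$, then $(B,m)$ is valid exactly for $m\in\{0,m_0,\dots,m_{\lambda(B)}\}$.

An \emph{event with label $i$} is the last position of a $\cT_i$-run that starts beyond a fixed large threshold.

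\medskip\noindent\textbf{Claim 1.}
Every event $n$ with label $i$ has a unique valid pair $(B,m)$ such that $h\mid B$ and $z_n$ satisfies \eqref{eq:code}, and $m\equiv i\pmod5$. Events with distinct pairs occur in the lexicographic order of their pairs.

\smallskip\noindent\emph{Proof of Claim 1.}
Existence follows from Lemma~\ref{lem:sound} and Proposition~\ref{prop:tests}(1). Let $z$ and $z'$ satisfy \eqref{eq:code} for valid pairs $(B,m)<(B',m')$. Since $0\le m\le B$, $0\le m'\le B'$ and $A>K+2$, we get $z'^A-z^A\ge1$. This gives uniqueness. It also gives
\[ z'^N-z^N\ge z'^{N-A}(z'^A-z^A)\ge z'^{78R}. \]
As every event satisfies $n=z_n^N+O(z_n^{31R})$, the statement on the order follows.\hfill$\diamond$

\medskip
A \emph{reading} is an event with label $0$ whose preceding event has a non-zero label. That label is the \emph{value} of the reading. A reading is \emph{certified} if it is the first reading after some certificate.

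\medskip\noindent\textbf{Claim 2.}
Let $n'$ be a large certificate. Then the first reading after $n'$ exists, its pair is $(B,0)$ with $B=z_{n'}+O(1)$, and its value is $m_{\lambda(B-h)}\bmod5$.

\smallskip\noindent\emph{Proof of Claim 2.}
Put $\zeta=z_{n'}$. Consider a multiple $B$ of $h$ in $[\frac23\zeta,\frac32\zeta]$ and a valid pair $(B,m)$. Proposition~\ref{prop:tests}(2) provides a number $z=B+o(1)$ that passes the corresponding tests tightly. It is good by Lemma~\ref{lem:cert}(2). Lemma~\ref{lem:complete} gives an event $n$ with $z_n^A=z^A+o(1)$, so its pair is $(B,m)$.

By Claim~1, the events in this range come in non-empty blocks, one for each $B$. Within a block, the second components of the pairs are $0,m_0,\dots,m_{\lambda(B)}$, in this order and possibly with repetitions. By \eqref{eq:label}, the label is $0$ exactly when the second component is $0$. So, apart from the first block in the range, each block contains exactly one reading, namely its first event. The value of this reading is $m_{\lambda(B-h)}\bmod5$. Finally, $n'=\zeta^N+O(\zeta^{41R})$. Hence the block of $B$ lies before $n'$ if $B<\zeta-1$, and after $n'$ if $B>\zeta+1$.\hfill$\diamond$

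\medskip
By Claim~2 there are infinitely many readings. So every large certified reading comes from a large certificate, and is described by Claim~2. Call $\lambda(B-h)$ its \emph{level}. By Claim~1, the levels do not decrease along the word. Every large $j$ occurs as a level: for the certificate $n'=\nu_{j+1}$, we have $B-h=(1+o(1))\nu_{j+1}^{1/N}$, so that \eqref{eq:gaps} gives
\[ \sz_p(m_j)\le B-h<m_{j+1}\le\sz_p(m_{j+1}). \]
By \eqref{eq:label}, the value of a certified reading of level $j$ determines both $j\bmod2$ and $\beta(j)$.

Let $X$ be the set of certified readings whose value indicates a different parity than the value of the preceding certified reading. Let $X'$ be the set of readings with value $2$ or $4$. All notions involved are past-definable. From some point on, $X$ consists of exactly one position for each level $j$, in increasing order, and this position lies in $X'$ iff $\beta(j)=1$. For large $j$, this position exceeds $m_j>j$. So there is room to print the missing initial letters of $\beta$ by a finite change of $X$ and $X'$. Hence the word produces $\beta$.
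\end{proof}

This also completes the proof of Theorem~\ref{thm:main}.

\section{How difficult are the theories of traces?}\label{sec:consequences}

\subsection{One recurrence}

\begin{thm}\label{thm:lrs}
There is a non-degenerate integer linear recurrence sequence, with all roots of multiplicity at most two, whose sign word is universal.
\end{thm}

\begin{proof}
Write $(2+\ii)^n=a_n+b_n\ii$ and $\theta=\arg(2+\ii)$, so that $z_n=b_n/a_n$. The number $(2+\ii)/(2-\ii)=(3+4\ii)/5$ is not an algebraic integer, hence not a root of unity. So $\theta/\pi$ is irrational. Let $C\ge1$ be a common denominator of the coefficients of the $H_i$, and put
\[ u_n=C\prod_{j=0}^ra_{n+j}^{\Delta}\cdot\Bigl(\sum_{j=0}^rH_j(z_{n+j})-n\Bigr). \]
As $\Delta$ is even, the sign word of $(u_n)$ is $\alpha_\theta$. It is universal by Lemma~\ref{lem:single}.

The numbers $a_{n+j}$ and $b_{n+j}$ are integer linear forms in $a_n$ and $b_n$. Hence
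\begin{equation}\label{eq:lrs}
u_n=f(a_n,b_n)-n\,g(a_n,b_n)
\end{equation}
for homogeneous integer polynomials $f,g$ of degree $\Delta'=(r+1)\Delta$. So the characteristic roots are among the numbers $(2+\ii)^j(2-\ii)^{\Delta'-j}$, and they have multiplicity at most two. No quotient of two distinct ones is a root of unity.
\end{proof}

By Theorem~\ref{thm:simple}, multiplicity one is impossible. A finite automaton that reads a recursive word can only print a recursive word. So the recursive $\omega$-words over $\{0,1\}$ are \emph{exactly} those that finite automata print from this one sign word.

\subsection{Model checking}

\begin{cor}\label{cor:mc}
The problem of deciding whether a given trace of a given system satisfies a given MSO-sentence has Turing degree $\mathbf 0''$. It keeps this degree for first order sentences, or formulas of linear temporal logic, and one fixed trace of one system of dimension four, defined by a single polynomial inequality. In dimension at most three, all systems are tame.
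\end{cor}

\begin{proof}
The upper bound is contained in the proof of Lemma~\ref{lem:degree}. For
\[ M=\begin{pmatrix}2&-1&0&0\\1&2&0&0\\0&0&1&1\\0&0&0&1\end{pmatrix},\qquad s=\begin{pmatrix}1\\0\\0\\1\end{pmatrix}, \]
the orbit consists of the points $(a_n,b_n,n,1)$. By \eqref{eq:lrs}, the trace for the inequality $f(x_1,x_2)>x_3\,g(x_1,x_2)$ is universal, and Lemma~\ref{lem:degree} applies. First order sentences can be translated effectively into linear temporal logic by Kamp's theorem (see \cite{PP}).

The polynomial $\chi$ of a wild system has a pair of non-real roots and a repeated root. Being real, it has degree at least four.
\end{proof}

\begin{rem}
Undecidability persists for prefix-independent properties, which are decidable for diagonalisable systems \cite{AKKOW}. Indeed, from $p$ one can compute a sentence saying that, beyond every position, some $\cT_i$-run starts. By Proposition~\ref{prop:tests} and Lemmas~\ref{lem:sound}, \ref{lem:complete} and~\ref{lem:cert}, it holds iff $W(p)\ne\emptyset$. The sets $P_i$ in Lemma~\ref{lem:single} are defined locally, so this also applies to $\alpha_\theta$.
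\end{rem}

\begin{rem}
Theorem~\ref{thm:main} classifies systems, not individual traces. A wild system also has trivial traces, and we do not determine the decidability of each of its traces. Nor do we say anything about the Skolem and Positivity problems, since our formulas relate many positions of the orbit to each other. We have not tried to minimise the degrees of the $H_i$.
\end{rem}

\subsection{Markov chains and bi-infinite traces}

The passage from recurrences to Markov chains is standard, cf.\ \cite{AAOW,Markov}. We include the short argument.

\begin{cor}
There is a finite Markov chain with positive rational transition probabilities and a rational initial distribution, and a rational threshold, with the following property. The word that records when the probability of the first state exceeds the threshold is universal.
\end{cor}

\begin{proof}
Take $(u_n)$ from Theorem~\ref{thm:lrs}, of order $k$. Choose a row vector $w$ and a companion matrix $C$ with $wC^n=(u_n,\dots,u_{n+k-1})$. Let $E$ be the $k\times k$ identity matrix extended by a column of entries $-1$, and put $E'=E^{\mathsf T}(EE^{\mathsf T})^{-1}$. Then $EE'$ is the identity, the rows of $E$ sum to $0$, and so do the columns of $E'$.

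Let $\upsilon$ be the uniform distribution on $k+1$ states, and let $J$ be the square matrix all of whose rows are $\upsilon$. For small rational $\varepsilon>0$, the matrix $J+\varepsilon E'CE$ is positive and stochastic, and $\upsilon+\varepsilon wE$ is a distribution. After $n$ steps, the distribution is $\upsilon+\varepsilon^{n+1}wC^nE$. Its first entry exceeds $1/(k+1)$ iff $u_n>0$.
\end{proof}

If $M$ is invertible, the orbit $(M^ns)_{n\in\Z}$ has bi-infinite traces $(\Z,\le,P_1,\dots,P_r)$.

\begin{cor}
Let $M$ be invertible. All bi-infinite traces of $(M,s)$ have decidable MSO-theories if and only if $(M,s)$ is tame.
\end{cor}

\begin{proof}
If $(M,s)$ is tame, so is $(M^{-1},M^{-1}s)$. Both halves of a bi-infinite trace then have decidable MSO-theories by Theorem~\ref{thm:main}(1). So does their concatenation, by Shelah's composition method \cite{Shelah}.

If $(M,s)$ is wild, some bi-infinite trace with one predicate has a universal right half. This trace is recursive. Kuske, Liu and Moskvina \cite[Section~5.2]{KLM} proved that both halves of a recursive bi-infinite word with a decidable MSO-theory have decidable MSO-theories. So the MSO-theory of this trace is undecidable.
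\end{proof}

\end{document}
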